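\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\proof}{\smallskip\noindent{\it Proof.} }
\newcommand{\e}{\epsilon}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\grd}{\mathrm{Graph}_d}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Local partitions of hyperfinite graphs\\ with polynomially many queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Suppose that a graph of maximum degree $d$ falls into pieces of at most $k$ vertices when an $\e$ fraction of its edges is deleted. We give a local rule that finds pieces of at most $k$ vertices, deletes an $O(\sqrt\e)$ fraction of the edges, and makes $(dk/\e)^{O(1)}$ queries. Such a bound was known for minor-closed classes, while the general bounds were exponential in $k$. A second rule deletes a $3\e+\delta$ fraction and, for fixed $d$ and $\delta$, looks only to distance $O(\log k)$. Polynomially many queries and logarithmic distance are both necessary. It follows that the independence ratio and similar parameters are testable with polynomial overhead in every hyperfinite class.

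\tableofcontents

\section{Introduction}
\subsection{Weak convergence and hyperfiniteness}
Let $d\ge2$ and let $\grd$ be the set of finite simple graphs with degrees at most $d$. We write $B_r(u)$ for the rooted ball of radius $r$ around $u$, and $U^{r,d}$ for the set of isomorphism types of such balls. For $\alpha\in U^{r,d}$, let $p_G(\alpha)$ be the proportion of vertices of $G$ whose $r$-ball has type $\alpha$. A sequence $\{G_n\}\subset\grd$ with $|V(G_n)|\to\infty$ is {\bf weakly convergent} if all the sequences $p_{G_n}(\alpha)$ converge \cite{BS}.

A {\bf $k$-partition} of $G$ is a partition of $V(G)$ into connected sets of at most $k$ vertices, called pieces. An edge is {\bf cut} if it joins two pieces. The graph is {\bf $(\e,k)$-hyperfinite} if some $k$-partition cuts at most $\e|E(G)|$ edges. A class is {\bf hyperfinite} if for each $\e>0$ there is a $k(\e)$ such that all its members are $(\e,k(\e))$-hyperfinite.

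The main theorem of Elek \cite{E1} concerns weakly convergent sequences of uniformly subexponential growth. It states that for every $\e>0$ there are $k$-partitions, for some $k$, that cut at most an $\e$ fraction of the edges and in which the proportion of vertices lying in pieces of any given isomorphism type converges. The proof uses ultraproducts and gives no bound on how far one has to look to find the pieces.

\subsection{Local partition rules}
Let every vertex carry an independent uniform {\bf seed} in $[0,1]$. A {\bf $k$-partition rule} starts from a vertex $u$ and its seed. A {\bf query}, addressed to a vertex already seen, reveals the neighbours of that vertex and their seeds. Using only the seeded graph it has seen, the rule outputs a set of seen vertices containing $u$. We require that for every $G\in\grd$, almost surely, these outputs are the pieces of a single $k$-partition.

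Such a rule is a partition oracle in the sense of Hassidim, Kelner, Nguyen and Onak \cite{HKNO}; one of our queries costs $O(d)$ adjacency list queries. The rule has {\bf radius} $\rho$ if its output at $u$ is a subset of $B_\rho(u)$ determined by the seeded ball $B_\rho(u)$. A rule with at most $q$ queries has radius $q$, and a rule of radius $\rho$ needs at most $d^{\rho+1}$ queries.

\subsection{Partitions of hyperfinite graphs}
The qualitative theory is well understood. Elek's theorem holds for all hyperfinite classes, and a hyperfinite graph is determined by its local statistics up to a small edit distance; see Newman and Sohler \cite{NS} and Elek \cite{E2}. Two quantitative questions remain.

The first is the number of queries. On $(\e,k)$-hyperfinite graphs the oracle of \cite{HKNO} makes $2^{d^{O(k)}}$ queries and cuts $O(\e^{1/3}d|V(G)|)$ edges. A manuscript of Onak \cite{On} lowers the number of queries to a single exponential. We know of no earlier bound that is subexponential in $k$ and valid for all hyperfinite graphs. For minor-closed classes, where $k(\e)$ is polynomial in $1/\e$, Levi and Ron \cite{LR} obtained a quasi-polynomial oracle, and Kumar, Seshadhri and Stolman \cite{KSS} a polynomial one. The seed of the latter was shortened in \cite{KLS}. A random walk oracle whose cost depends on $|V(G)|$ is used in \cite{Yo}.

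The second is the number of cut edges. Schramm \cite{Sch} used a local rule to pass from a hyperfinite limit object to the graphs near it. With edges counted per vertex, his argument turns $\e$ into $3\e\log(2d/\e)$. The finitary version in \cite{BSS} and Lov\'asz's version for graphings \cite{Lo} also lose a logarithmic factor. These arguments work with all connected sets of at most $k$ vertices, and so look to distance of order at least $k$.

\subsection{The main theorem}
Given a $k$-partition of $G$ and a connected graph $H$, let $V_H(G)$ be the set of vertices whose piece induces a copy of $H$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds for all $d,k\ge2$ and $0<\e,\delta<1$.
\begin{description}
\item[(a)] There is a $k$-partition rule with at most $(dk/\e)^C$ queries that cuts, in expectation, at most $C\sqrt\e\,|E(G)|$ edges of every $(\e,k)$-hyperfinite $G\in\grd$.
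\item[(b)] There is a $k$-partition rule of radius at most $C\delta^{-3}\ln d\,\ln(dk)$ that cuts, in expectation, at most $(3\e+\delta)|E(G)|$ edges of every $(\e,k)$-hyperfinite $G\in\grd$.
\item[(c)] Take either rule and let $\rho$ be its radius. There are numbers $\theta_H(\alpha)\in[0,1]$ such that for every weakly convergent $\{G_n\}\subset\grd$ and every $H$,
$$\frac{|V_H(G_n)|}{|V(G_n)|}\longrightarrow c_H:=\sum_{\alpha\in U^{\rho,d}}\theta_H(\alpha)\lim_{n\to\infty}p_{G_n}(\alpha)\quad\mbox{in probability.}$$
\end{description}
\end{theorem}

Parts (b) and (c) contain Elek's theorem (Subsection \ref{seq}). Part (a) gives a polynomial oracle for every class with polynomial $k(\e)$, so it contains the query bound of \cite{KSS}. For $d\ge3$ the dependence on $k$ is optimal, up to the exponent in (a) and up to a factor depending on $d$ and $\delta$ in (b); see Proposition \ref{lower}. We do not know whether one rule can have both the query bound of (a) and an $O(\e)$ cut.

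In Section \ref{testing} we use (a) to test graph parameters (Theorem \ref{test}). In Section \ref{stat} we use (b) to remove Schramm's logarithm for finite graphs, and to prove the Newman--Sohler theorem with balls of radius $O(\log k)$ (Theorem \ref{global}).

The rule in (a) is based on the following process. Each vertex holds a unit vector. In each round it adds the vector held at the end of a random walk, and normalizes the sum. When the two vectors disagree, normalization inflates all coordinates. A small set with small boundary keeps most of its own coordinates, and these cannot be inflated indefinitely. So $O(\log k)$ rounds bring about agreement at most vertices, and a recursion tree of this depth has polynomial size. The remaining vertices are handled by shorter walks.

The closest precedent for the square root in (a) is the work of Kwok and Lau \cite{KL} and Oveis Gharan and Trevisan \cite{OT}. They use the probability that a walk stays in a set of volume $k$ and conductance $\e$ to find one set of volume $k^{O(1)}$ and conductance $O(\sqrt\e)$. Our proof also uses a logarithmic inequality of Donsker--Varadhan type \cite{DV}, a Caccioppoli estimate and correlated sampling \cite{KT,Ho}. Part (b) combines correlated sampling with ball growing \cite{Aw} and multiplicative weights \cite{FS}.

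\section{From vectors to partitions}
\subsection{Basic notions}
Isolated vertices form their own pieces, so we assume that $G=(V,E)$ has none. We split each seed into countably many independent random variables. One of them is used to order the vertices, for breaking ties and listing neighbours.

Let $P$ be the transition matrix of the simple random walk, $L=I-P$, and $\pi(u)=\deg(u)/2|E|$. The symbol $\Av$ denotes the average over the $2|E|$ oriented edges $(u,v)$, and $\bE$ denotes expectation over the seeds. For real functions on $V$ put $\langle f,g\rangle=\sum_u\pi(u)f(u)g(u)$ and $\|g\|^2=\langle g,g\rangle$. Then
\begin{equation}\label{green}
\langle f,Lg\rangle=\tfrac12\Av\,(f(u)-f(v))(g(u)-g(v)).
\end{equation}
We write $|x|$ and $|x|_1$ for the Euclidean norm and the $\ell^1$-norm of a vector. For a real or vector valued function $F$ on $V$, let
$$D(F)=\Av|F(u)-F(v)|^2 .$$

In the analysis we fix a $k$-partition $\cS$ that cuts at most $\e|E|$ edges. The rules have no access to it. For $g:V\to[0,\infty)$ let
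$$D_\cS(g)=\sum_{S\in\cS}D(g1_S).$$
An oriented edge contributes $(g(u)-g(v))^2$ to this average if it lies in a piece of $\cS$, and $g(u)^2+g(v)^2$ otherwise. Hence $D(g)\le D_\cS(g)$ and $D_\cS(1)\le2\e$.

\subsection{Rounding}
Let $\Lambda$ be a finite set of labels. Give each $\lambda\in\Lambda$ an independent Poisson process of unit intensity on $[0,1]\times[0,\infty)$. Let $a:\Lambda\to[0,1]$ be nonzero. A point $(y,t)$ of the process of $\lambda$ lies {\bf under} $a$ if $y\le a(\lambda)$. Let $\lambda(a)$ be the label of the point under $a$ with the least $t$. The next lemma is standard \cite{KT,Ho}.

\begin{lemma}\label{round}
$\mathrm{Prob}(\lambda(a)\ne\lambda(b))\le|a-b|_1/|a|_1$.
\end{lemma}
\proof The first point under $\max(a,b)$ fails to lie under $\min(a,b)$ with probability $|a-b|_1/|\max(a,b)|_1$. If it does lie under $\min(a,b)$, then $\lambda(a)=\lambda(b)$. \qed

When all vertices are labelled, a {\bf cell} is a maximal connected set of vertices with the same label. Both rules end with a {\bf refinement step}: each cell is replaced by a $k$-partition of it that cuts the fewest edges, with ties broken by the order of the vertices.

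\begin{lemma}\label{refine}
The refinement step cuts at most $\e|E|$ further edges.
\end{lemma}
\proof In each cell, the components of its intersections with the pieces of $\cS$ form a $k$-partition. Only edges cut by $\cS$ are cut by these partitions. \qed

\section{The averaging process}
\subsection{A single scale}
Throughout, $K=2^{17}$ and $R=\lceil4K\ln k\rceil$. For $\tau\ge1$ let
$$Q=Q_\tau=(I+\tau L)^{-1}=\frac1{1+\tau}\sum_{t\ge0}\Bigl(\frac\tau{1+\tau}\Bigr)^tP^t .$$
Thus $Q(u,\cdot)$ is the law of the endpoint of a walk from $u$ whose length is geometric with mean $\tau$. The matrix $\pi(u)Q(u,v)$ is symmetric. Since $L\ge0$, we have $I-Q\le\tau L$ as quadratic forms. Therefore
\begin{equation}\label{energy}
\sum_{u,v}\pi(u)Q(u,v)(g(u)-g(v))^2\le\tau D(g).
\end{equation}

For $u\in V$ and $0\le r<R$, let $z_r(u)$ be independent vertices with laws $Q(u,\cdot)$. Let $e_u$ be the standard basis vector of $\mathbb R^V$ at $u$. The {\bf averaging process at scale $\tau$} is
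$$x_0(u)=e_u,\qquad x_{r+1}(u)=\frac{x_r(u)+x_r(z_r(u))}{|x_r(u)+x_r(z_r(u))|}.$$
These are unit vectors with nonnegative coordinates. So is the concatenation
$$\psi(u)=R^{-1/2}\bigl(x_0(u),\dots,x_{R-1}(u)\bigr).$$

\begin{lemma}\label{growth}
For every fixed $g:V\to[0,\infty)$,
$$\bE\sum_{u,v}\pi(u)Q(u,v)\,g(u)^2\,|\psi(u)-\psi(v)|^2\le8\tau D_\cS(g)+\frac{\|g\|^2}K .$$
\end{lemma}
\proof Both sides are sums over the pieces of $\cS$, so we may assume that $g$ vanishes outside one piece $S$. Put
$$m_r(u)=\sum_{w\in S}x_r(u)(w),\qquad\Phi_r=\sum_{u\in S}\pi(u)g(u)^2\ln m_r(u).$$
For $u\in S$ we have $m_0(u)=1$ and $x_r(u)(u)>0$. By the Cauchy--Schwarz inequality, $m_r(u)\le\sqrt k$. Hence
\begin{equation}\label{ends}
\Phi_0=0,\qquad\Phi_R\le\tfrac12\|g\|^2\ln k .
\end{equation}
For nonnegative unit vectors $x,y$,
$$\ln\frac2{|x+y|}=-\frac12\ln\Bigl(1-\frac{|x-y|^2}4\Bigr)\ge\frac{|x-y|^2}8 .$$
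So if $u\in S$ and $z_r(u)=v$, then
\begin{equation}\label{step}
\ln m_{r+1}(u)-\ln m_r(u)\ge\ln\frac{m_r(u)+m_r(v)}{2m_r(u)}+\frac{|x_r(u)-x_r(v)|^2}8 .
\end{equation}

To control the first term on the right we use the inequality
\begin{equation}\label{pair}
a^2\ln\frac{s+t}{2s}+b^2\ln\frac{s+t}{2t}\ge-2(a-b)^2 .
\end{equation}
Here $a,b,s,t\ge0$, we assume $s>0$ if $a>0$ and $t>0$ if $b>0$, and terms with coefficient zero are omitted. To prove it, assume $(a,b)\ne(0,0)$. By $\ln y\ge2-2y^{-1/2}$ and Cauchy--Schwarz, the left side is at least $2(a^2+b^2)-2\sqrt{2(a^4+b^4)}$. Moreover,
$$\sqrt{2(a^4+b^4)}-(a^2+b^2)=\frac{(a^2-b^2)^2}{\sqrt{2(a^4+b^4)}+a^2+b^2}\le\frac{(a^2-b^2)^2}{2(a^2+b^2)}\le(a-b)^2 .$$
This proves (\ref{pair}).

Now group the terms $(u,v)$ and $(v,u)$, using the symmetry of $\pi(u)Q(u,v)$. By (\ref{pair}) and (\ref{energy}),
$$\sum_{u,v}\pi(u)Q(u,v)g(u)^2\ln\frac{m_r(u)+m_r(v)}{2m_r(u)}\ge-\tau D(g).$$
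The vertices $z_r(u)$ are independent of $x_r$, so (\ref{step}) gives
$$\bE(\Phi_{r+1}-\Phi_r)\ge-\tau D(g)+\frac18\,\bE\sum_{u,v}\pi(u)Q(u,v)g(u)^2|x_r(u)-x_r(v)|^2 .$$
Sum over $r<R$, multiply by $8/R$, and apply (\ref{ends}). The lemma follows since $4\ln k/R\le1/K$. \qed

\subsection{Smoothing}
Lemma \ref{growth} compares the two ends of a long walk. To compare the two ends of an edge we pass to
$$\varphi=Q\psi,\qquad h=1-|\varphi|^2 .$$
Note that $0\le h\le1$ and $|h(u)-h(v)|\le2|\varphi(u)-\varphi(v)|$. Also, $h(u)$ is the variance of $\psi(v)$ when $v$ has law $Q(u,\cdot)$. Hence
\begin{equation}\label{var}
h(u)\le\sum_vQ(u,v)|\psi(u)-\psi(v)|^2 .
\end{equation}

\begin{lemma}\label{cacc}
For $g:V\to[0,\infty)$ put $A(g)=\Av g(u)^2|\varphi(u)-\varphi(v)|^2$. Then
$$A(g)\le\frac2\tau\langle g^2,h\rangle+4D(g).$$
\end{lemma}
\proof Let $\Gamma(u)=\sum_vP(u,v)|\varphi(u)-\varphi(v)|^2$, so that $A(g)=\langle g^2,\Gamma\rangle$. Expanding the square gives $\Gamma=2\varphi\cdot L\varphi+Lh$. Since $\tau L\varphi=\psi-\varphi$ and $2\varphi\cdot\psi\le1+|\varphi|^2$, we obtain
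$$\Gamma\le h/\tau+Lh.$$
By (\ref{green}) and Cauchy--Schwarz,
\begin{align*}
\langle g^2,Lh\rangle&\le\Av|g(u)-g(v)|\,(g(u)+g(v))\,|\varphi(u)-\varphi(v)|\\
&\le2\sqrt{D(g)A(g)}\le\tfrac12A(g)+2D(g).
\end{align*}
Thus $A(g)\le\langle g^2,h\rangle/\tau+\frac12A(g)+2D(g)$. \qed

The vector $\varphi(u)$ is of little use where $h(u)$ is close to $1$. We shall pass those vertices on to the scale $\tau/K$, by replacing the weight $g$ with $gh$. The quantity that controls this step is
$$X_\tau(g)=D_\cS(g)+\frac{\|g\|^2}{K\tau}.$$

\begin{proposition}\label{one}
For every fixed $g:V\to[0,\infty)$,
$$\bE\,D(g\varphi)\le42X_\tau(g),\qquad\bE\,X_{\tau/K}(gh)\le170X_\tau(g).$$
\end{proposition}
\proof Write $X=X_\tau(g)$. By (\ref{var}) and Lemma \ref{growth}, $\bE\langle g^2,h\rangle\le8\tau X$. By Lemma \ref{cacc}, $\bE A(g)\le20X$. The identity
$$g(u)\varphi(u)-g(v)\varphi(v)=g(u)(\varphi(u)-\varphi(v))+(g(u)-g(v))\varphi(v)$$
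gives $D(g\varphi)\le2A(g)+2D(g)$, and the first claim follows.

Apply the same identity with $h$ in place of $\varphi$ on the edges inside pieces of $\cS$, and use $h\le1$ on the other edges. This gives $D_\cS(gh)\le8A(g)+2D_\cS(g)$, whose expectation is at most $162X$. The second term of $X_{\tau/K}(gh)$ is $\|gh\|^2/\tau\le\langle g^2,h\rangle/\tau$, whose expectation is at most $8X$. \qed

\subsection{Combining the scales}\label{scales}
Let $J$ be the least nonnegative integer with $K^{J+1}\ge1/\e$. Put $\tau_j=K^{J-j}$ for $0\le j\le J$, so that $\tau_0\le1/\e$ and $\tau_J=1$. For $j<J$ run independent averaging processes at the scales $\tau_j$, obtaining $\psi_j,\varphi_j,h_j$. Put $\varphi_J(u)=e_u$ and
$$g_0=1,\qquad g_{j+1}=g_jh_j\quad(j<J).$$
Let $a_j(u)$ be the coordinatewise square of $g_j(u)\varphi_j(u)$, and let $a(u)$ be the concatenation of $a_0(u),\dots,a_J(u)$. Its coordinates are indexed by the labels $(j,r,w)$ and $(J,w)$, where $j<J$, $r<R$ and $w\in V$.

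\begin{proposition}\label{all}
We have $\frac12\le|a(u)|_1\le1$ for every $u$, and
$$\bE\Av|a(u)-a(v)|_1\le18K\sqrt\e .$$
\end{proposition}
\proof For $j<J$,
$$g_j^2-g_{j+1}^2=(1+h_j)\,g_j^2(1-h_j)=(1+h_j)|a_j|_1,$$
and $g_J^2=|a_J|_1$. The left sides add up to $1$, which proves the first claim.

Let $X_j=X_{\tau_j}(g_j)$, so $X_0\le3\e$. The function $g_j$ is independent of the process at scale $\tau_j$. Hence Proposition \ref{one}, applied conditionally on $g_j$, gives
$$\bE X_j\le3\e\cdot170^j .$$
By definition $\|g_j\|^2\le K\tau_jX_j$. We also have $\bE D(g_j\varphi_j)\le2K\,\bE X_j$ for every $j\le J$. For $j<J$ this follows from Proposition \ref{one}, and for $j=J$ from $D(g_J\varphi_J)=2\|g_J\|^2$.

The coordinatewise squares of two vectors $x,y$ are at $\ell^1$-distance at most $|x-y|\,|x+y|$. Two applications of Cauchy--Schwarz now give
\begin{align*}
\bE\Av|a_j(u)-a_j(v)|_1&\le2\bigl(\bE\|g_j\|^2\bigr)^{1/2}\bigl(\bE D(g_j\varphi_j)\bigr)^{1/2}\\
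&\le2\sqrt2\,K\sqrt{\tau_j}\cdot3\e\cdot170^j\le9K\sqrt\e\,\Bigl(\frac{170}{\sqrt K}\Bigr)^j .
\end{align*}
Since $\sqrt K>340$, summing over $j$ completes the proof. \qed

\section{The proof of Theorem \ref{main}}
\subsection{Polynomially many queries}
The vectors $\varphi_j(u)$ are averages over possibly the whole graph, so we estimate them by sampling. Let $M=\lceil(J+1)^4/\e\rceil$. For $j<J$, $1\le i\le M$ and $u\in V$, take further independent vertices $y_{j,i}(u)$ with laws $Q_{\tau_j}(u,\cdot)$. Put
$$\tilde\varphi_j(u)=\frac1M\sum_{i=1}^M\psi_j(y_{j,i}(u)),\qquad\tilde\varphi_J=\varphi_J .$$
Define $\tilde h_j$, $\tilde g_j$ and $\tilde a$ from these vectors exactly as before. The proof of $\frac12\le|\tilde a(u)|_1\le1$ is unchanged.

\begin{lemma}\label{sample}
$\bE|\tilde a(u)-a(u)|_1\le6\sqrt\e$ for every $u$.
\end{lemma}
\proof Let $\xi=\sum_{j<J}|\tilde\varphi_j(u)-\varphi_j(u)|$. Given $\psi_j$, the vector $\tilde\varphi_j(u)$ is an average of $M$ independent unit vectors with mean $\varphi_j(u)$. So $\bE\xi\le J/\sqrt M$. All the numbers $h_j,\tilde h_j$ lie in $[0,1]$. Hence, at the vertex $u$,
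$$|\tilde g_j-g_j|\le2\xi,\qquad|\tilde g_j\tilde\varphi_j-g_j\varphi_j|\le3\xi,\qquad|\tilde a_j-a_j|_1\le6\xi .$$
Sum over $j\le J$ and use the choice of $M$. \qed

Each walk is generated from the seed of its starting vertex, and the Poisson process of a label $(j,r,w)$ or $(J,w)$ from the seed of $w$. Give $u$ the label $\lambda(\tilde a(u))$. By Lemma \ref{round}, Proposition \ref{all} and Lemma \ref{sample}, the expected fraction of edges whose ends have different labels is at most
\begin{equation}\label{labels}
(36K+24)\sqrt\e .
\end{equation}
It remains to bound the cost of computing a label and the size of a cell.

Computing $x_r(y)$ recursively takes at most $2^r-1$ walks and yields $x_0(y),\dots,x_{r-1}(y)$ on the way. So the label of $u$ is computed with at most $W=(J+1)M2^R$ walks. The Poisson processes that are needed belong to $u$ and to endpoints of these walks.

Whether the walk to $z_r(v)$ is needed is decided by the $y_{j,i}(u)$ and by the walks of later rounds. In particular, it is independent of the length of that walk. The expected total length of the needed walks is therefore at most $W\tau_0\le W/\e$. Call $u$ {\bf slow} if this total exceeds $W/\e^2$, which has probability at most $\e$. We abandon the computation at a slow vertex and give that vertex a private label instead. This cuts at most $2\e|E|$ further edges in expectation. Every label is now found with at most $W/\e^2+1$ queries.

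For $A\subseteq V$ let $\vol(A)=\sum_{v\in A}\deg(v)$. Put
$$N=\lceil4(J+1)Rd^2M^24^R/\e\rceil.$$

\begin{lemma}\label{large}
The expected total volume of the cells with more than $N$ vertices is at most $\e|E|$.
\end{lemma}
\proof A label $(J,w)$ can only be chosen by $w$. Fix a label $\lambda=(j,r,w)$ with $j<J$. In the process at scale $\tau_j$, let
$$I_t=\{v:x_t(v)(w)>0\},\qquad Y_t=\vol(I_t).$$
Then $I_0=\{w\}$ and $I_{t+1}=I_t\cup\{v:z_t(v)\in I_t\}$.

Given $I_t$, the sum $\sum_v\deg(v)1\{z_t(v)\in I_t\}$ has independent terms in $[0,d]$. Its mean is $Y_t$ by reversibility, so its variance is at most $dY_t$. Hence
$$\bE(Y_{t+1}^2+dY_{t+1}\mid I_t)\le4Y_t^2+3dY_t\le4(Y_t^2+dY_t),$$
and $\bE(Y_r^2+dY_r)\le2d^24^R$.

Every vertex with label $\lambda$ belongs to $T_\lambda=\{u:y_{j,i}(u)\in I_r\mbox{ for some }i\}$. Given $I_r$, the volume of $T_\lambda$ is bounded by a sum of independent terms in $[0,d]$ with mean $MY_r$. Therefore
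$$\bE\vol(T_\lambda)^2\le\bE(M^2Y_r^2+dMY_r)\le2d^2M^24^R .$$
The cells with more than $N$ vertices have total volume at most $\sum_\lambda\vol(T_\lambda)^2/N$. This sum has $JR|V|\le2JR|E|$ terms, and the lemma follows. \qed

The rule can now be stated. Starting at $u$, it explores the cell of $u$ by breadth-first search, computing the label of each vertex it meets. If it finds $N+1$ vertices of the cell, it stops and outputs $\{u\}$. Otherwise it knows the whole cell, performs the refinement step on it, and outputs the piece of $u$.

The outputs form a $k$-partition of every $G\in\grd$. If $G$ is $(\e,k)$-hyperfinite, then (\ref{labels}), the bound for slow vertices and Lemmas \ref{large} and \ref{refine} show that the expected fraction of cut edges is at most
$$(36K+24)\sqrt\e+4\e.$$
The rule computes at most $d(N+1)+1$ labels. Since $2^R\le2k^{4K}$ and $J\le\ln(1/\e)$, the number of queries is $(dk/\e)^{O(1)}$. This proves (a). \qed

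\subsection{Logarithmic radius}
We prove (b) with $4\delta$ in place of $\delta$, which suffices. Let
$$s=\lceil1+2\delta^{-1}\ln(dk)\rceil,\qquad T=\lceil2\delta^{-2}(s+1)\ln d\rceil .$$

\begin{lemma}\label{centre}
There is a map $c:V\to V$ such that $c(u)\in B_s(u)$ for every $u$, and $c(u)\ne c(v)$ for at most $(\e+\delta)|E|$ edges $uv$.
\end{lemma}
\proof Take the graph induced on a piece of $\cS$ and a vertex $w$ in it. Let $n_i$ be the number of edges spanned by the ball of radius $i$ around $w$ in this graph. Choose the least $i$ with $n_{i+1}\le(1+\delta)n_i$. If $i\ge1$, then $(1+\delta)^{i-1}\le n_i\le dk$, so $i\le s$. At most $\delta n_i$ edges leave the ball. Put $c=w$ on the ball, remove the ball, and repeat in the remaining graph. The balls span disjoint sets of edges, so at most $\delta|E|$ edges are cut in addition to those cut by $\cS$. \qed

Define probability vectors $p^t_u$ on $V$ as follows. The vector $p^1_u$ is uniform on $B_s(u)$, and
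$$\sigma^t_{uv}(w)=\mathrm{sign}\bigl(p^t_u(w)-p^t_v(w)\bigr),\qquad\ell^t_u=\sum_vP(u,v)\sigma^t_{uv},$$
$$p^{t+1}_u(w)=p^t_u(w)\,e^{-\delta\ell^t_u(w)}/Z^t_u ,$$
where $Z_u^t$ is the normalizing constant. Since $|\ell^t_u(w)|\le1$, Hoeffding's lemma gives
$$\ln Z^t_u\le-\delta\,\ell^t_u\cdot p^t_u+\delta^2/2.$$
Also $p^1_u(c(u))\ge d^{-s-1}$ and $p^{T+1}_u(c(u))\le1$. Taking logarithms in the recursion at $w=c(u)$, we obtain
\begin{equation}\label{regret}
\frac1T\sum_{t=1}^T\ell^t_u\cdot p^t_u\le\frac1T\sum_{t=1}^T\ell^t_u(c(u))+\frac{(s+1)\ln d}{\delta T}+\frac\delta2\le\frac1T\sum_{t=1}^T\ell^t_u(c(u))+\delta .
\end{equation}

Since $\sigma^t_{uv}=-\sigma^t_{vu}$, every family of vectors $b_u\in\mathbb R^V$ satisfies
$$\sum_u\pi(u)\,\ell^t_u\cdot b_u=\tfrac12\Av\sigma^t_{uv}\cdot(b_u-b_v)\le\tfrac12\Av|b_u-b_v|_1 .$$
Equality holds for $b_u=p^t_u$. For $b_u=e_{c(u)}$ the right side is at most $\e+\delta$. Put $\bar p_u=T^{-1}\sum_{t=1}^Tp^t_u$. Averaging (\ref{regret}) with respect to $\pi$ and using convexity, we get
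$$\tfrac12\Av|\bar p_u-\bar p_v|_1\le\e+2\delta .$$

Give $u$ the label $\lambda(\bar p_u)$, with the Poisson process of $w$ generated from the seed of $w$. Then perform the refinement step. By Lemmas \ref{round} and \ref{refine}, the expected fraction of cut edges is at most $(2\e+4\delta)+\e$.

The label of $u$ lies in $B_s(u)$ and is determined by the seeded ball $B_{s+T}(u)$. All vertices with that label lie in $B_{2s}(u)$. So the rule has radius $3s+T=O(\delta^{-3}\ln d\,\ln(dk))$. This proves (b). \qed

\subsection{Convergent sequences}\label{seq}
Consider any $k$-partition rule of radius $\rho\ge1$. The probability that $u\in V_H(G)$ depends only on the type $\alpha$ of $B_\rho(u)$; call it $\theta_H(\alpha)$. These events are independent for two vertices at distance more than $2\rho$. Therefore
\begin{equation}\label{moments}
\bE\frac{|V_H(G)|}{|V(G)|}=\sum_{\alpha\in U^{\rho,d}}\theta_H(\alpha)p_G(\alpha),\qquad\mathrm{Var}\frac{|V_H(G)|}{|V(G)|}\le\frac{d^{2\rho+1}}{|V(G)|}.
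\end{equation}
Chebyshev's inequality gives (c), and Theorem \ref{main} is proved. \qed

To recover deterministic partitions as in \cite{E1}, let the $G_n$ be $(\e,k)$-hyperfinite and use the rule of (b). By Markov's inequality, it cuts at most $(3\e+2\delta)|E(G_n)|$ edges with probability at least $\delta/5$. With probability tending to $1$, all the ratios in (\ref{moments}) are within $|V(G_n)|^{-1/4}$ of their means. For each large $n$ choose seeds with both properties. For the remaining $n$ take any $k$-partition that cuts at most $\e|E(G_n)|$ edges.

\subsection{The dependence on $k$}
A connected graph with at most $k$ vertices is $(\e,k)$-hyperfinite for every $\e$. Such graphs already force the orders of growth in Theorem \ref{main}.

\begin{proposition}\label{lower}
There is a $c>0$ such that the following holds for $d\ge3$ and all large $k$. Suppose that a $k$-partition rule cuts, in expectation, at most $c|E(G)|$ edges of every connected cubic graph $G$ with at most $k$ vertices. Then it makes at least $ck$ queries in the worst case, and its radius is at least $c\ln k$.
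\end{proposition}
\proof By \cite{Bo}, there is an absolute $c_1>0$ such that for every large even $n$ some cubic graph on $n$ vertices has at least $c_1|A|$ edges leaving each set $A$ with $|A|\le n/2$. Take $n\in\{k-1,k\}$. A rule with $q$ queries outputs pieces of at most $3q+1$ vertices. If $3q+1\le n/2$, it cuts at least $c_1n/2=c_1|E|/3$ edges.

By \cite{ES}, there is a connected cubic graph with at most $k$ vertices and girth at least $c_2\ln k$, for an absolute $c_2>0$. If $2\rho+1$ is less than the girth, every piece output by a rule of radius $\rho$ induces a tree. Then more than a third of the edges are cut. \qed

\noindent{\bf Remark.} For fixed $d$ and $\delta$, the rule of (b) also makes polynomially many queries in $k$, but the exponent depends on $d$ and $\delta$. The natural common strengthening of (a) and (b) would be a rule with $(dk/\e)^{O(1)}$ queries that cuts $O(\e)|E(G)|$ edges. We have neither proved nor disproved that one exists. We have also made no attempt to optimize the constants in (a), and the exponent is very large. Only the refinement step uses exhaustive search. If it is omitted, the rule of (a) performs polynomially many operations on real numbers and has pieces of at most $N=(dk/\e)^{O(1)}$ vertices.

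\section{Testing additive graph parameters}\label{testing}
Call a graph parameter $\zeta$ {\bf $b$-additive} if $|V(G)|\zeta(G)$ is additive over disjoint unions and changes by at most $b$ when an edge is deleted. The following parameters, of the kind studied in \cite{E1}, are examples.
\begin{itemize}
\item The independence ratio and the matching ratio, with $b=1$.
\item The edit distance, per vertex, from a nonempty property closed under subgraphs and disjoint unions, with $b=1$.
\item The proportion of eigenvalues of the combinatorial Laplacian that are at most a given number, with $b=1$.
\item The logarithm, per vertex, of the partition function of independent sets or of matchings at activity $\lambda>0$, with $b=\ln(1+\lambda)$.
\end{itemize}
A tester may sample uniform random vertices as well as make queries.

\begin{theorem}\label{test}
There is an absolute constant $C'$ with the following property. For every $b$-additive $\zeta$ there is a tester that makes at most $(dk/\e)^{C'}$ queries and, for every $(\e,k)$-hyperfinite $G\in\grd$, estimates $\zeta(G)$ within $C'bd\sqrt\e$ with probability at least $2/3$.
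\end{theorem}
\proof Apply the rule of Theorem \ref{main}(a), and let $G'$ be $G$ with the cut edges deleted. By Markov's inequality, $|\zeta(G)-\zeta(G')|\le3Cbd\sqrt\e$ with probability at least $5/6$.

By additivity, $\zeta(G')$ is the average over $u\in V(G)$ of the value of $\zeta$ on the piece of $u$. Each such value is within $bd/2$ of the value of $\zeta$ on a single vertex. The tester outputs the average over $\lceil2/\e\rceil$ random vertices $u$. By Chebyshev's inequality, this is within $bd\sqrt\e$ of $\zeta(G')$ with probability at least $7/8$. \qed

Thus, in a hyperfinite class, the error $\gamma\in(0,1)$ is achieved with $(dk(\e)/\e)^{O(1)}$ queries, where $\e$ is a small constant times $\min\{1,(\gamma/bd)^2\}$. The number of queries is polynomial in $1/\gamma$ whenever $k(\e)$ is polynomial in $1/\e$.

\section{Local statistics at logarithmic radius}\label{stat}
\begin{theorem}\label{global}
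Let $\rho=O(\delta^{-3}\ln d\,\ln(dk))$ be the radius in Theorem \ref{main}(b). Let $G,F\in\grd$, suppose that $G$ is $(\e,k)$-hyperfinite, and put
$$\eta=\sum_{\alpha\in U^{\rho,d}}|p_G(\alpha)-p_F(\alpha)| .$$
\begin{description}
\item[(a)] $F$ has a $k$-partition that cuts at most
$$\Bigl((3\e+\delta)\frac{|E(G)|}{|V(G)|}+\frac{d\eta}2\Bigr)|V(F)|$$
edges.
\item[(b)] If $|V(G)|=|V(F)|=n$ and $n\ge n_0(d,k,\delta)$, then $F$ can be made isomorphic to $G$ by adding and deleting at most $(3\e+2\delta+\eta)dn$ edges.
\end{description}
\end{theorem}
\proof Run the rule of Theorem \ref{main}(b) on both graphs. The expected number of cut edges at a vertex lies in $[0,d]$ and depends only on the type of its $\rho$-ball. So the expected numbers of cut edges per vertex in $G$ and in $F$ differ by at most $d\eta/2$. This proves (a).

In the setting of (b), it also shows that the expected number of cut edges in the two graphs together is at most $(3\e+\delta+\eta/2)dn$. For each $\alpha$ we have $\sum_H\theta_H(\alpha)=1$, and only finitely many $H$ occur. Hence (\ref{moments}) gives, for large $n$,
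$$\bE\sum_H\bigl||V_H(G)|-|V_H(F)|\bigr|\le(\eta+\delta)n .$$
Match as many pieces of $G$ as possible with isomorphic pieces of $F$. The sum above counts the vertices of the unmatched pieces in both graphs. These pieces span at most $(\eta+\delta)dn/2$ edges in expectation.

Delete those edges and all cut edges from both graphs. The results are isomorphic, and the expected number of deletions is at most $(3\e+2\delta+\eta)dn$. Some choice of the seeds achieves this bound. \qed

\noindent{\bf Remark.} For finite graphs, part (a) replaces the factor $3\log(2d/\e)$ of \cite{Sch} by $3+o(1)$, with the same $k$. Part (b) is a quantitative form of the theorem of \cite{NS} and \cite{E2}. In it the radius is logarithmic in $k$, and the required accuracy of the statistics does not depend on $k$.

\end{document}
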